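\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathsf d}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title[Locally optimal transport from volume to Poisson]{Locally optimal transport from volume to Poisson:\\ recurrence, property (T) and $L^2$-Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the invariant couplings of the volume measure and a Poisson process which are locally optimal for the quadratic cost, on any noncompact manifold with a cocompact unimodular group of isometries. No moment condition is imposed. There is none if the manifold is recurrent, exactly one if the group has Kazhdan's property (T), and there are infinitely many in all other cases. For a nonamenable group, there is exactly one such coupling among the factors of the process if and only if the first $L^2$-Betti number vanishes and there is no nonzero homomorphism to $\R$. In hyperbolic space $\mathbb H^d$ this happens precisely for $d\ge3$.

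For an arbitrary point process with a spectral gap we prove that the locally optimal couplings are in bijection with the cohomology classes of Laguerre tessellations. Under property (T), every ergodic point process of unit intensity therefore has exactly one, even if all couplings have infinite mean cost.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

(a) A coupling of two measures is \emph{locally optimal} if no cyclic exchange of finitely many partners makes it cheaper. For compactly supported measures this is the same as minimizing the total cost. If the cost is quadratic and the first measure has a density, exactly one coupling has this property \cite{McC}.

Huesmann and Sturm \cite{HS} began the corresponding theory for infinite mass. They proved that there is a unique equivariant coupling of minimal cost per unit volume between the Lebesgue measure and a stationary point process, provided that this cost is finite. For the Poisson process and the quadratic cost it is finite precisely in dimensions $d\ge3$. Their minimizer is locally optimal, but so is its composition with any translation \cite[Remark 3.4]{HS}.

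Local optimality makes sense for a single configuration and needs no integrability. This suggests two questions. When does an invariant locally optimal coupling exist? And when does local optimality determine the coupling, as it does in the classical theory? We answer both for the Poisson process on all spaces of the following class.

\medskip
(b) Let $M$ be a connected, complete, noncompact Riemannian manifold with distance $\dd$. Let $G$ be a closed unimodular group of isometries such that $M/G$ is compact. Examples are Euclidean spaces, symmetric spaces of noncompact type, and infinite normal covers of closed manifolds. In particular, every infinite finitely generated group occurs. Put $c(x,y)=\dd(x,y)^2/2$.

A coupling $q$ of $\vol$ and a point process $\mu$ is called \emph{locally optimal} if, almost surely,
\[
\sum_{i=1}^n c(x_i,\xi_i)\le\sum_{i=1}^n c(x_i,\xi_{i+1})
\qquad\text{for all }n\text{ and all }(x_i,\xi_i)\in\supp q,\quad \xi_{n+1}:=\xi_1 .
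\]
It is \emph{invariant} (\emph{ergodic}) if the law of $(\mu,q)$ is $G$-invariant (and ergodic). It is a \emph{factor} if, in addition, $q$ is a measurable function of $\mu$. We count invariant couplings by the laws of $(\mu,q)$. A locally optimal coupling is always induced by a map $T\colon M\to\supp\mu$ with $T_*\vol=\mu$, that is, by a \emph{fair allocation}. Our main result is a trichotomy.

\begin{theorem}\label{thm:main}
Let $\mu$ be the Poisson process with intensity measure $\vol$.
\begin{enumerate}
\item[(i)] If $M$ is recurrent, there is no invariant locally optimal coupling of $\vol$ and $\mu$.
\item[(ii)] If $G$ has Kazhdan's property \textup{(T)}, there is exactly one. It is a factor, and its mean cost is finite and minimal among all invariant couplings.
\item[(iii)] In all other cases there are infinitely many ergodic ones, among them couplings of finite but arbitrarily large mean cost.
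\end{enumerate}
\end{theorem}

Recurrence refers to Brownian motion. Thus the threshold at $d=2$ is an instance of the distinction between recurrence and transience, and uniqueness characterizes property (T).

\medskip
(c) The couplings in (iii) may use randomness beyond $\mu$. Uniqueness among factors is decided by a different invariant of the group, its first $L^2$-Betti number $\beta^{(2)}_1(G)$.

\begin{theorem}\label{thm:factor}
Let $G$ be nonamenable. Then the Poisson process has a locally optimal factor allocation. It is the only one if and only if $\beta_1^{(2)}(G)=0$ and every continuous homomorphism $G\to\R$ vanishes. Otherwise there is a continuum of them.
\end{theorem}

Property (T) and the $L^2$-Betti numbers of simple Lie groups are known \cite{BHV,Bor,KPV}. This gives three regimes.

\begin{corollary}
Let $M$ be an irreducible symmetric space of noncompact type and $G$ the identity component of its isometry group. The numbers of locally optimal allocations to the Poisson process are as follows.
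\begin{center}\upshape
\begin{tabular}{l|c|c}
$M$ & factor & invariant\\ \hline
the hyperbolic plane & $\infty$ & $\infty$\\
real or complex hyperbolic space, $\dim_\R M\ge3$ & $1$ & $\infty$\\
all other spaces & $1$ & $1$
\end{tabular}
\end{center}
\end{corollary}

(d) The uniqueness assertions come from a classification which applies to general point processes. A function $v$ on $\Xi=\supp\mu$, thought of as a list of prices, defines a \emph{Laguerre tessellation}: the site $x$ goes to the center $\xi$ which minimizes $c(x,\xi)+v(\xi)$. Call a random $v$ a \emph{price cocycle} if these minima exist and the differences $v(\xi)-v(\xi')$ are equivariant. Two price cocycles are \emph{cohomologous} if they differ by an equivariant function plus a random constant. The words ``equivariant,'' ``unit intensity'' and ``spectral gap'' refer to an action of $G$ on the probability space; see Section~\ref{sec:setup}.

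\begin{theorem}\label{thm:class}
Let $\mu$ be an equivariant point process of unit intensity, and assume that the action has a spectral gap. Then each cohomology class of price cocycles contains exactly one element, up to additive constants, whose Laguerre tessellation is fair. This defines a bijection from the cohomology classes onto the equivariant locally optimal couplings of $\vol$ and $\mu$.
\end{theorem}

\begin{corollary}\label{cor:T}
If $G$ has property \textup{(T)}, every ergodic point process of unit intensity has exactly one invariant locally optimal coupling with $\vol$. It is a factor. It minimizes the mean cost whenever some invariant coupling has finite mean cost.
\end{corollary}

The corollary covers cases in which there is nothing to minimize. For instance, give the points of a Poisson process independent multiplicities $N$ with $\E N<\infty$ and $\E[N\log^2N]=\infty$, and normalize the intensity. Since volume grows at most exponentially, every invariant coupling has infinite mean cost.

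\medskip
(e) The closest earlier results are the following. Huesmann \cite{Hue} extended the existence and uniqueness of minimizers to manifolds with a free cocompact action of a discrete group, again assuming finite mean cost. Holroyd, Janson and W\"astlund \cite{HJW} studied locally optimal matchings in $\R^d$. Huesmann, Mattesini and Otto \cite{HMO,HMO2} proved that no stationary locally optimal matching of two planar Poisson processes exists, and noted that the same holds for allocations. The Euclidean case of Theorem~\ref{thm:main}(i) is thus theirs. We follow their overall strategy, but replace the harmonic approximation theorem, on which it rests, by an elementary energy inequality.

The use of a spectral gap to construct factor matchings goes back to Lyons and Nazarov \cite{LN}; see \cite{SY} for matchings with optimal tails on nonamenable graphs. Other probabilistic characterizations of property (T) are given in \cite{CW,GW,MR}. Further ideas which we borrow are credited where they are used.

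\medskip
(f) To summarize, the new points are these:
\begin{itemize}
\item We determine the number of invariant locally optimal Poisson allocations for every pair $(M,G)$, and decide the uniqueness of the factor allocation for every nonamenable $G$.
\item Given a spectral gap, we construct and classify locally optimal couplings without using a cost functional.
\item Given a spectral gap, we show that the potential of every locally optimal coupling is cohomologous to one with square integrable increments. This brings Hilbert space cohomology to bear without a moment assumption.
\end{itemize}
We treat only the quadratic cost, and we do not decide when the factor allocation is unique for amenable $G$.

\subsection{Outline}
Section~\ref{sec:setup} fixes the notation and collects the facts on representations which we quote. It also states a deterministic lemma on Laguerre tessellations, whose proof is postponed to Section~\ref{sec:det}.

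In Section~\ref{sec:uniq} we show that a cohomology class contains at most one fair tessellation, and give a condition under which only the trivial class can occur. In Section~\ref{sec:constr} we construct fair tessellations as limits of auctions in which the centers may exceed their capacity. Theorem~\ref{thm:class} and Corollary~\ref{cor:T} are proved there.

Section~\ref{sec:poisson} deals with the Poisson process and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:factor}. Its last part, on recurrent manifolds, does not depend on Sections~\ref{sec:uniq} and~\ref{sec:constr}.

\section{Set-up and basic concepts}\label{sec:setup}

We write $dx$ for $\vol$ and $dg$ for Haar measure. The group $G$ acts properly on $M$, and it is second countable and compactly generated. Constants $C$ may change from line to line.

\subsection{Equivariance and mass transport}
Let $G$ act measurably on a standard probability space $(\Omega,\P)$, preserving $\P$. A random object $F$ on $M$ is \emph{equivariant} if $F^{g\omega}=gF^\omega$ almost surely for each $g$. For a function this reads $f^{g\omega}(gx)=f^\omega(x)$. An invariant random object is equivariant on its canonical space. Throughout, $\mu$ is an equivariant, almost surely nonzero, locally finite counting measure with support $\Xi$.

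Choose $0\le\chi\in C_c^\infty(M)$ and normalize $dg$ so that
\[
\int_G\chi(g^{-1}x)\,dg=1\quad\text{for all }x,\qquad \int_M\chi\,dx=1 .
\]
For random functions on $M$ and on $\Xi$, respectively, put
\[
\av f=\E\int\chi f\,dx,\qquad \E^0f=\E\int\chi f\,d\mu ,
\]
and write $\av A$ and $\P^0(A)$ in the case of indicators. Tightness, medians and convergence in probability refer to these measures. We always assume that $\mu$ has \emph{unit intensity}, that is, $\E^01=1$. The \emph{mean cost} of a coupling $q$ is $\E\int\chi(x)c(x,\xi)\,dq$.

If $f\ge0$ is equivariant and $K\subset M$ is compact, then $\E\int_Kf\,dx\le C_K\av f$, and similarly on $\Xi$. Hence an equivariant property which holds almost surely under $\av\cdot$ (or $\P^0$) holds almost surely at almost every site (or at every center).

The \emph{mass transport principle} states that
\begin{equation}\label{eq:mtp}
\E\int\chi(x)\,d\gamma(x,y)=\E\int\chi(y)\,d\gamma(x,y)
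\end{equation}
for every equivariant random measure $\gamma$ on $M\times M$. To see this, insert $\int\chi(g^{-1}y)\,dg$ on the left, move $g$ to the first variable by invariance, and use unimodularity. For an equivariant map $T\colon M\to\Xi$ define the \emph{load} $\ell_T(\xi)=\vol(T^{-1}\xi)/\mu\{\xi\}$. Then \eqref{eq:mtp} gives, for equivariant $f\ge0$ and $T'$,
\begin{equation}\label{eq:load}
\av{f\circ T}=\E^0[\ell_Tf],\qquad \E^0\ell_T=1,\qquad \E^0|\ell_T-\ell_{T'}|\le2\av{T\ne T'} .
\end{equation}

The kernel $\kappa(x,y)=\int\chi(g^{-1}x)\chi(g^{-1}y)\,dg$ is symmetric, invariant and bounded, and $\int\kappa(x,y)\,dy=1$. It vanishes when $\dd(x,y)\ge r_0$, for some constant $r_0$. We put
\[
\kappa f(x)=\int\kappa(x,y)f(y)\,dy,\qquad \rho(x)=\int\kappa(x,\xi)\,d\mu(\xi).
\]
By \eqref{eq:mtp}, $\av\rho=1$.

\subsection{Prices}
For $v\colon\Xi\to\R$ let
\[
\varphi_v(x)=\inf_{\xi\in\Xi}\,[c(x,\xi)+v(\xi)] .
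\]
Call $v$ \emph{admissible} if $\varphi_v>-\infty$ almost everywhere. The following lemma concerns a fixed configuration.

\begin{lemma}\label{lem:det}
\begin{enumerate}
\item[(i)] Let $(x_n)$ be bounded and $\xi_n\to\infty$. Along a subsequence, $c(x_n,\xi_n)-c(z,\xi_n)\to\infty$ for all $z$ in some open ball.
\item[(ii)] For $\xi\ne\xi'$ and compact $K$,
\[
\lim_{\delta\to0}\ \sup_{t\in\R}\ \vol\{x\in K:|c(x,\xi)-c(x,\xi')-t|\le\delta\}=0 .
\]
\item[(iii)] Let $v$ be admissible. Then $c(x,\xi)+v(\xi)\to\infty$ as $\xi\to\infty$, locally uniformly in $x$, and $\varphi_v$ is locally Lipschitz. For almost every $x$ the minimizer $T_vx$ is unique, $\nabla\varphi_v(x)=\nabla_xc(x,T_vx)$ and $|\nabla\varphi_v(x)|=\dd(x,T_vx)$.
\item[(iv)] A coupling $q$ of $\vol$ and $\mu$ is locally optimal if and only if $q=(\mathrm{id},T_v)_*\vol$ for an admissible $v$. This $v$ is unique up to an additive constant and can be chosen measurably in $q$.
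\end{enumerate}
\end{lemma}

So a price cocycle is a random admissible $v$ with equivariant differences. By (iv), every equivariant locally optimal coupling determines a price cocycle up to a constant. The \emph{reduced cost} of a price cocycle $v$ is the equivariant function
\[
k(x,\xi)=c(x,\xi)+v(\xi)-\varphi_v(x)\ge0 .
\]
We say that a random function is \emph{trivial} if it is the sum of an equivariant function and a random constant. If $v,v'$ are price cocycles and $T_{v'}$ is fair, then
\begin{equation}\label{eq:coh}
\varphi_{v'}-\varphi_v\text{ is trivial}\quad\Longrightarrow\quad v'\text{ is cohomologous to }v .
\end{equation}
Indeed, $v'(\xi)-v(\xi)$ is the average of $\varphi_{v'}-\varphi_v-k(\cdot,\xi)$ over the cell $T_{v'}^{-1}\xi$.

\subsection{Cocycles and spectral gap}
Let $\pi$ be a continuous orthogonal representation of $G$ on a real Hilbert space. A \emph{cocycle} is a continuous map $\sigma$ from $G$ to this space with $\sigma(gh)=\sigma(g)+\pi(g)\sigma(h)$. It is a \emph{coboundary} if $\sigma(g)=\pi(g)F-F$ for some $F$. Limits of cocycles are uniform on compact sets. We say that $\pi$ has a \emph{gap} if for some compact $S\subset G$
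\begin{equation}\label{eq:gap}
\|F\|^2\le C\int_S\|\pi(g)F-F\|^2\,dg\qquad\text{for all }F .
\end{equation}
This is equivalent to the absence of almost invariant vectors. It implies that limits of coboundaries are coboundaries. On $L^2(\Omega)$ we use $\pi(g)F=F\circ g^{-1}$. The action has a \emph{spectral gap} if the subspace $L^2_0(\Omega)$ of centered functions has a gap. We quote four facts.
\begin{enumerate}
\item[(F1)] If $G$ has property (T), every ergodic action has a spectral gap, and every cocycle of every representation is a coboundary \cite[Chapter 1 and Theorem 2.12.4]{BHV}.
\item[(F2)] If $G$ does not have property (T), some representation has a cocycle which is not a limit of coboundaries (Shalom \cite{Sha}; see \cite[Section 3.2]{BHV}).
\item[(F3)] $G$ is nonamenable if and only if the regular representation $L^2(G)$ has a gap \cite[Appendix G]{BHV}.
\item[(F4)] $\beta_1^{(2)}(G)=0$ if and only if every cocycle in $L^2(G)$ is a limit of coboundaries \cite[Theorem A and Porism 2.10]{KPV}.
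\end{enumerate}

For a random locally integrable function $u$ on $M$ with equivariant increments $u(x)-u(y)$, put
\[
\sigma_u(g)=\int\bigl(\chi(g^{-1}x)-\chi(x)\bigr)u(x)\,dx .
\]
A change of variables shows that $\sigma_u$ satisfies the cocycle identity. If $u$ itself is equivariant, then $\sigma_u(g)=\pi(g)F-F$ with $F=\int\chi u\,dx$.

\begin{lemma}\label{lem:exp}
Assume that the action has a spectral gap.
\begin{enumerate}
\item[(i)] There are $R$ and $C$ such that every bounded equivariant $f$ satisfies
\[
\av{f^2}-\av f^2\le C\Bigl\langle\int_{B(x,R)}|f(x)-f(y)|^2\,dy\Bigr\rangle .
\]
\item[(ii)] For $\delta>0$ there is $C_\delta$ such that every equivariant closed set $U\subset M$ with $\av U\ge\delta$ satisfies $\av{\dd(x,U)>r}\le C_\delta e^{-r/C_\delta}$ for all $r\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The left side is $\int\chi(x)\Var_\P f(x)\,dx$ plus the variance of $x\mapsto\E f(x)$ under $\chi\,dx$. Since $\pi(g)[f(x)]=f(gx)$, it is at most
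\[
C\int_S\int\chi(x)\,\E|f(gx)-f(x)|^2\,dx\,dg+\iint\chi(x)\chi(y)\,\E|f(x)-f(y)|^2\,dx\,dy .
\]
In the first term insert $f(y)$, with $y$ distributed as $\chi\,dy$, and use the triangle inequality. The claim follows with $R$ larger than the diameter of $\supp\chi\cup S\supp\chi$.

(ii) Let $U_j=\{\dd(\cdot,U)\le jR\}$ and $a_j=1-\av{U_j}$. Apply (i) to $1_{U_j}$ and use \eqref{eq:mtp}. This gives $\delta a_j\le C(a_j-a_{j+1})$.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

The first observation needs no spectral gap. As in \cite{ST}, a bounded function of the prices takes the place of integrability.

\begin{proposition}\label{prop:inj}
If $v,v'$ are cohomologous price cocycles and $T=T_v$, $T'=T_{v'}$ are both fair, then $T=T'$.
\end{proposition}

\begin{proof}
We may assume that $p=v'-v$ is equivariant. For almost every $x$,
\begin{align*}
c(x,Tx)+v(Tx)&\le c(x,T'x)+v(T'x),\\
c(x,T'x)+v'(T'x)&\le c(x,Tx)+v'(Tx),
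\end{align*}
with strict inequalities if $Tx\ne T'x$. Adding them gives $p(T'x)\le p(Tx)$, strictly if $Tx\ne T'x$. By \eqref{eq:load}, both $\arctan p(Tx)$ and $\arctan p(T'x)$ have mean $\E^0\arctan p$. Hence $\av{T\ne T'}=0$.
\end{proof}

The gradient of the potential $\varphi_v$ need not have finite moments. On the set where the transport distance is bounded, however, $\varphi_v$ has a deterministic modulus of growth, and a spectral gap forces this set to be nearby.

\begin{proposition}\label{prop:triv}
Assume that the action has a spectral gap and that every cocycle in $L^2(\Omega)$ is a coboundary. Then the price cocycle of every equivariant locally optimal coupling is cohomologous to $0$. In particular, there is at most one such coupling.
\end{proposition}

\begin{proof}
Let $v$ be the price cocycle and $\varphi=\varphi_v$. Let $U$ be the closed set of those $y$ for which some minimizer $\xi_y$ of $c(y,\cdot)+v$ satisfies $\dd(y,\xi_y)\le K$. Choose $K$ so that $\av U>0$. For $y\in U$ and any $x$ we have $\varphi(x)\le c(x,\xi_y)+v(\xi_y)\le c(x,\xi_y)+\varphi(y)$. Thus
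\[
|\varphi(x)-\varphi(y)|\le\tfrac12\bigl(\dd(x,y)+K\bigr)^2\qquad(x,y\in U).
\]
Let $u(x)$ be the minimum of $\varphi$ over the points of $U$ nearest to $x$. Then $\varphi-u$ is equivariant, and for all $x,y\in M$
\[
|u(x)-u(y)|\le\tfrac12\bigl(2\dd(x,U)+2\dd(x,y)+K\bigr)^2 .
\]
Now $\sigma_u(g)=\iint\chi(x)\chi(g^{-1}y)(u(y)-u(x))\,dx\,dy$. By Lemma~\ref{lem:exp}(ii) and dominated convergence, $\sigma_u$ is a continuous map into $L^2(\Omega)$. Hence $\sigma_u(g)=\pi(g)F-F$ for some $F\in L^2(\Omega)$. Multiply by $\chi(g^{-1}x)$ and integrate over $G$:
\[
\kappa u(x)-\int\chi u\,dy=\int_G\chi(g^{-1}x)\,\pi(g)F\,dg-F .
\]
The integral on the right is an equivariant function of $x$, so $\kappa u$ is trivial. Since $u-\kappa u$ and $\varphi-u$ are equivariant, $\varphi$ is trivial. So is $\varphi_0=\dd(\cdot,\Xi)^2/2$. Now apply \eqref{eq:coh} and Proposition~\ref{prop:inj}.
\end{proof}

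\section{Construction of locally optimal couplings}\label{sec:constr}

In this section $v$ is a fixed price cocycle with reduced cost $k$. We look for an equivariant surcharge which makes the tessellation fair.

\subsection{Auctions with soft capacities}
For finitely many centers, fair Laguerre tessellations are classical \cite{AHA}. We use an ascending price procedure in the spirit of \cite{Ber}, but let the capacity of a center grow with its price.

\begin{lemma}\label{lem:auction}
For each $n\ge1$ there is an equivariant $p_n\colon\Xi\to[0,\infty)$ with $\E^0p_n\le n$ such that the load $\ell_n$ of $T_n=T_{v+p_n}$ satisfies
\begin{equation}\label{eq:soft}
\ell_n\le1+p_n/n,\qquad\text{with equality on }\{p_n>0\}.
\end{equation}
It is a measurable function of $\mu$ and of the differences of $v$.
\end{lemma}

\begin{proof}
Start with $p^0=0$. Given an equivariant $p^j\ge0$, let $\ell^j$ be the load of $T^j=T_{v+p^j}$. It is finite by \eqref{eq:load}. For $t\ge p^j(\xi)$, let $\ell^j(\xi,t)$ be the load which $\xi$ would have if its own surcharge alone were raised to $t$. This is a nonincreasing function of $t$, and it is continuous because ties are null sets. Let $p^{j+1}(\xi)$ be the least $t\ge p^j(\xi)$ with $\ell^j(\xi,t)\le1+t/n$.

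If the surcharge of $\xi$ is raised in this step, equality holds at the new value. Raising the other surcharges can only enlarge the cell of $\xi$. By induction,
\begin{equation}\label{eq:ind}
\ell^j\ge1+p^j/n\qquad\text{on }\{p^j>0\}.
\end{equation}
Hence $\E^0p^j\le n$, and $p^j$ increases to a finite limit $p_n$.

By Lemma~\ref{lem:det}(iii), only finitely many centers ever compete for a given site. Thus $T^jx=T_nx$ for large $j$, for almost every $x$. By \eqref{eq:load}, $\ell^j\to\ell_n$ in $L^1(\P^0)$, so \eqref{eq:ind} passes to the limit on $\{p_n>0\}$. Likewise, almost every $x\in T_n^{-1}\xi$ eventually lies in the cell which defines $\ell^j(\xi,p^{j+1}(\xi))$. Fatou's lemma gives $\ell_n\le1+p_n/n$.
\end{proof}

We use the equivariant functions
\begin{gather*}
k_n(x)=k(x,T_nx),\qquad \psi_n(x)=\min_\xi\,[k(x,\xi)+p_n(\xi)]=k_n(x)+p_n(T_nx),\\
s_{m,n}(x)=k_n(x)+p_m(T_nx)-\psi_m(x)\ge0 .
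\end{gather*}
Thus $\varphi_{v+p_n}=\varphi_v+\psi_n$, and $s_{m,n}(x)$ is what $x$ loses by choosing $T_nx$ at the prices $v+p_m$.

\begin{lemma}\label{lem:conv}
Suppose that $\E^0|\ell_n-1|\to0$, that $(k_n)$ is tight, and that $s_{m,n}\to0$ in probability as $n\ge m\to\infty$. Then $\av{T_n\ne T}\to0$ for an equivariant, fair, locally optimal map $T$.
\end{lemma}

\begin{proof}
For each $L$, the quantity $\max\{\dd(x,\xi):k(x,\xi)\le L\}$ is finite. Hence $\dd(x,T_nx)$ is tight. Consider the sites $x\in\supp\chi$ for which $T_nx$ and $T_mx$ are distinct and within distance $R$ of $x$, and $s_{m,n}(x)\le\delta$. They lie in finitely many sets as in Lemma~\ref{lem:det}(ii), one for each pair of centers within distance $R$ of $\supp\chi$. By dominated convergence their probability tends to $0$ with $\delta$, uniformly in $m,n$. Therefore $\av{T_n\ne T_m}\to0$.

Along a subsequence, $T_nx$ is thus eventually constant for almost every $x$. Call the limit $Tx$. Then $\av{T_n\ne T}\to0$ for the whole sequence, and $T$ is fair by \eqref{eq:load}. The inequalities defining local optimality pass from the graphs of the $T_n$ to the graph of $T$ and to its closure.
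\end{proof}

\subsection{Limits under a spectral gap}

\begin{theorem}\label{thm:exist}
If the action has a spectral gap, then $\av{T_n\ne T}\to0$ for an equivariant, fair, locally optimal map $T$. Its price cocycle is cohomologous to $v$.
\end{theorem}

\begin{proof}
(i) \emph{Tightness.} Let $0<\eps<1/4$. We claim that there is $L$ such that for all $n$ and $t$
\begin{equation}\label{eq:spread}
\P^0(p_n\le t)\ge\eps\quad\Longrightarrow\quad\av{\psi_n>t+L}\le\eps .
\end{equation}
Let $A=\{p_n\le t\}$ and let $U$ be its closed $r_0$-neighborhood. By \eqref{eq:mtp}, $\av{\rho1_U}\ge\eps$. Since $\rho$ is integrable, $\av U\ge\delta(\eps)>0$. By Lemma~\ref{lem:exp}(ii) there is $r=r(\eps)$ with $\av{\dd(x,A)>r}\le\eps/2$. Choose $L$ so that, with probability at least $1-\eps/2$, we have $k(x,\xi)\le L$ for all centers within distance $r$ of $x$. This proves \eqref{eq:spread}.

In the other direction, $\psi_n\ge p_n\circ T_n$, and $\ell_n\ge1$ on $\{p_n>0\}$. By \eqref{eq:load},
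\begin{equation}\label{eq:dom}
\P^0(p_n>t)\le\E^0[\ell_n;p_n>t]\le\av{\psi_n>t}\qquad\text{for all }t\in\R .
\end{equation}
Let $t_n$ be the least $t$ with $\P^0(p_n\le t)\ge\eps$. By \eqref{eq:spread} and \eqref{eq:dom}, each of $p_n$ and $\psi_n$ lies in $[t_n,t_n+L]$ with probability at least $1-2\eps$. This interval contains every median $a_n$ of $\psi_n$. Hence $(p_n-a_n)$ and $(\psi_n-a_n)$ are tight.

(ii) \emph{The loads.} Since $\E^0\ell_n=1$, the positive and negative parts of $\ell_n-1$ have the same mean. If $t_n>0$, then $\E^0(1-\ell_n)_+\le\P^0(p_n=0)<\eps$. If $t_n=0$, then \eqref{eq:soft}, \eqref{eq:spread} and \eqref{eq:dom} give
\[
\E^0(\ell_n-1)_+\le L/n+\E^0[\ell_n;p_n>L]\le L/n+\eps .
\]
Thus $\E^0|\ell_n-1|\to0$. It follows that $(p_n\circ T_n-a_n)$ is tight, and therefore so is $k_n=\psi_n-p_n\circ T_n$.

(iii) \emph{Convergence.} Put $f=(p_m-a_m)-(p_n-a_n)$. Then
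\[
f(T_nx)-f(T_mx)=s_{m,n}(x)+s_{n,m}(x)\ge0,
\]
while by \eqref{eq:load}
\[
\av{\arctan f(T_nx)-\arctan f(T_mx)}\le\tfrac\pi2\,\E^0|\ell_n-\ell_m|\to0 .
\]
By (i) and (ii), $f(T_mx)$ is tight as $m,n\to\infty$. Hence $s_{m,n}\to0$ in probability, and Lemma~\ref{lem:conv} yields $T$. Write $T=T_{v'}$.

(iv) \emph{The class of the limit.} Pass to a subsequence along which $T_nx=Tx$ eventually, almost surely and for almost every $x$. Then the minimizers for $v+p_n$ at the sites of a compact set stay bounded. Otherwise there would be bounded $x_n$ with minimizers $\xi_n\to\infty$. For almost every $z$ and large $n$ we would have
\[
c(x_n,\xi_n)-c(z,\xi_n)\le c(x_n,Tz)-c(z,Tz),
\]
contrary to Lemma~\ref{lem:det}(i). So the functions $\varphi_v+\psi_n$ are locally uniformly Lipschitz. Their gradients converge to $\nabla\varphi_{v'}$ almost everywhere. Hence the increments of $\psi_n$ converge to those of $\varphi_{v'}-\varphi_v$.

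Subtract from $\psi_n-\psi_m$ a median, truncate the result at $\pm1$, and apply Lemma~\ref{lem:exp}(i). The right side tends to $0$ as $m,n\to\infty$ by dominated convergence. Thus $\psi_n-\psi_m$ minus its median tends to $0$ in probability. Along a further subsequence, and for suitable deterministic constants $a_n'$, the functions $\psi_n-a_n'$ converge almost everywhere to an equivariant function. This function has the increments of $\varphi_{v'}-\varphi_v$, so \eqref{eq:coh} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Combine Lemma~\ref{lem:det}(iv), Proposition~\ref{prop:inj} and Theorem~\ref{thm:exist}.
\end{proof}

\subsection{Limits under a cost bound}
Without a spectral gap we use a bound on the cost instead. For $v=0$ the limit is a minimizer in the sense of \cite{HS,Hue}.

\begin{proposition}\label{prop:cost}
Put $A_n=\av{k_n}+\E^0p_n^2/n$.
\begin{enumerate}
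\item[(i)] $A_n\le\E\int\chi(x)k(x,\xi)\,dq$ for every equivariant coupling $q$.
\item[(ii)] If $\sup_nA_n<\infty$, then $\av{T_n\ne T}\to0$ for an equivariant, fair, locally optimal map $T$. It minimizes $\E\int\chi k\,dq$ among equivariant couplings.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:load} and \eqref{eq:soft}, $\av{\psi_n}=A_n+\E^0p_n$, and $\E^0p_n$ is finite. Integrating $\psi_n(x)\le k(x,\xi)+p_n(\xi)$ against $\chi(x)\,dq$ proves (i).

For (ii), note that $\E^0|\ell_n-1|=2\E^0p_n/n\le2\sqrt{A_n/n}\to0$, and that $(k_n)$ is tight. Put $V_n=\av{k_n}+\E^0p_n^2/(2n)$. For $n\ge m$,
\begin{align*}
0\le\av{s_{m,n}}&=\av{k_n}+\E^0[\ell_np_m]-A_m-\E^0p_m\\
&\le\av{k_n}+\E^0[p_mp_n]/n-A_m\le V_n-V_m .
\end{align*}
So $(V_n)$ is nondecreasing and bounded, and $\av{s_{m,n}}\to0$. Lemma~\ref{lem:conv} yields $T$. Its minimality follows from (i) and Fatou's lemma.
\end{proof}

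\begin{proof}[Proof of Corollary~\ref{cor:T}]
By (F1), the canonical space of $\mu$ has a spectral gap. Theorem~\ref{thm:exist} with $v=0$ gives a locally optimal factor allocation $T$. Let $q$ be any invariant locally optimal coupling. In almost every ergodic component of the law of $(\mu,q)$, the process $\mu$ keeps its law. By (F1) and Proposition~\ref{prop:triv}, $q$ is induced by $T$ in each such component.

If some invariant coupling has finite mean cost, then $\av{\varphi_0}<\infty$. Since $k=c-\varphi_0$, Proposition~\ref{prop:cost} shows that the mean cost of $T$ is no larger.
\end{proof}

\section{The Poisson process}\label{sec:poisson}

From now on $\mu$ is Poisson with intensity measure $\vol$. It is ergodic because $G$ is noncompact. The space $\Omega$ may carry additional randomness. Equivariant vector fields $Z$ with $\|Z\|^2:=\av{|Z|^2}<\infty$ form a Hilbert space.

\subsection{Finite cost on transient manifolds}
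Recall that if $M$ is transient, then $\int_K|h|\,dx\le C_K\|\nabla h\|_{L^2(M)}$ for all compact $K$ and all $h\in W^{1,2}(M)$; see \cite[Section 1.5]{FOT}. The next proof is a stationary form of the comparison between the Wasserstein distance and the $H^{-1}$ norm \cite{Pey}.

\begin{proposition}\label{prop:trans}
If $M$ is transient, there is a locally optimal factor allocation of finite mean cost.
\end{proposition}

\begin{proof}
Let $f$ be a bounded, uniformly Lipschitz, equivariant function depending only on $\mu$. We first show that
\begin{equation}\label{eq:H-1}
|\av{f(\rho-1)}|\le C\|\nabla f\| .
\end{equation}
The map $h\mapsto\int h\,d(\mu-\vol)$ is an isometry from $L^2(M)$ into $L^2(\Omega)$. By Mecke's formula \cite{LP}, its adjoint sends $f(x)$ to the function
\[
y\mapsto h_y(x):=\E[f^{\mu+\delta_y}(x)-f^\mu(x)] .
\]
Thus $\int h_y(x)^2\,dy\le\E f(x)^2$ and $\int|\nabla h_y(x)|^2\,dy\le\E|\nabla f(x)|^2$. By \eqref{eq:mtp}, $h_y\in W^{1,2}(M)$ for almost every $y$, and $\int\chi(y)\|\nabla h_y\|_{L^2(M)}^2\,dy\le\|\nabla f\|^2$. Moreover,
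\[
\av{f(\rho-1)}=\iint\chi(x)\kappa(x,y)h_y(x)\,dx\,dy=\iint\chi(y)\kappa(x,y)h_y(x)\,dx\,dy .
\]
Transience now gives \eqref{eq:H-1}.

Take $v=0$ in Section~\ref{sec:constr} and $f=\varphi_{p_n}\wedge N$. Then
\[
f(x)-(p_n\wedge N)(T_nx)\ge c(x,T_nx)1_{\{\varphi_{p_n}(x)<N\}}=\tfrac12|\nabla f(x)|^2 .
\]
Also $f(x)\le c(x,\xi)+(p_n\wedge N)(\xi)$ for every center $\xi$. Integrating this against $\kappa$ gives $\av{f\rho}\le C+\E^0[p_n\wedge N]$. Together with \eqref{eq:load}, \eqref{eq:soft} and \eqref{eq:H-1}, we obtain
\[
\tfrac12\|\nabla f\|^2+\E^0[p_n(p_n\wedge N)]/n\le\av{f(1-\rho)}+C\le C\|\nabla f\|+C .
\]
So the left side is bounded uniformly in $n$ and $N$. Letting $N\to\infty$ bounds $\av{c(x,T_nx)}+\E^0p_n^2/n$. Since $k\le c$, Proposition~\ref{prop:cost}(ii) and Fatou's lemma complete the proof.
\end{proof}

\subsection{From cocycles to allocations}
Next we perturb the cost by a cohomology class, as Mather \cite{Mat} did for Lagrangian systems. Call a cocycle $\sigma$ in $L^2(\Omega)$ \emph{sub-Gaussian} if for each compact $S\subset G$ there is $\eps>0$ with $\sup_{g\in S}\E e^{\eps\sigma(g)^2}<\infty$.

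\begin{proposition}\label{prop:tilt}
Let $M$ be transient, and let $\sigma$ be a sub-Gaussian cocycle in $L^2(\Omega)$ which is not a limit of coboundaries. Then there are pairwise distinct equivariant, fair, locally optimal maps $T^{(t)}$, $t\in\R$. Their mean costs are finite and at least $t^2/C$.
\end{proposition}

\begin{proof}
(i) \emph{A random potential.} Put $u(x)=\int\chi(g^{-1}x)\sigma(g)\,dg$. This is a smooth random function, and $u(gx)=\sigma(g)+\pi(g)[u(x)]$. So its increments are equivariant, and $\sigma_u-\sigma$ is a coboundary.

On a compact set, $|\nabla u|\le C\int_S|\sigma(g)|\,dg$ for some compact $S$, and this bound has Gaussian tails. A ball of radius $r$ is covered by $e^{C(1+r)}$ translates of a fixed compact set. By a union bound, $Y(x)=\sup_y|\nabla u(y)|(1+\dd(x,y))^{-1/2}$ has all moments under $\av\cdot$. Since $|u(x)-u(y)|\le Y(x)(1+\dd(x,y))^{3/2}$, the same is true, for fixed $t$, of
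\[
A(x)=\sup_y\,\bigl[\,|t|\,|u(x)-u(y)|-\tfrac12c(x,y)\bigr].
\]

(ii) \emph{The allocation.} Let $v$ be the restriction of $tu$ to $\Xi$. We have
\[
\tfrac12c(x,\xi)-A(x)\le c(x,\xi)+v(\xi)-tu(x)\le\tfrac32c(x,\xi)+A(x).
\]
Hence $v$ is a price cocycle, and its reduced cost satisfies
\[
\tfrac12c-\tfrac32\varphi_0-2A\le k\le\tfrac32c+2A .
\]
By Proposition~\ref{prop:trans}, $\av{\varphi_0}<\infty$, and some equivariant coupling has finite mean reduced cost. By Proposition~\ref{prop:cost}, the maps $T_n$ for this $v$ converge to a fair, locally optimal map $T^{(t)}$, and $\sup_n\av{c(x,T_nx)}<\infty$. In particular, $T^{(t)}$ has finite mean cost.

(iii) \emph{Recovering $t$.} Let $\mathcal B$ be the closure, in the Hilbert space of equivariant vector fields, of the square integrable gradients of bounded, locally Lipschitz, equivariant functions. The function $\varphi_{v+p_n}-tu$ is equivariant and has a square integrable gradient. By truncation, this gradient lies in $\mathcal B$. The fields $\nabla\varphi_{v+p_n}$ are bounded in norm and converge in probability to $Z_t=\nabla_xc(x,T^{(t)}x)$. Hence they converge weakly, and
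\[
Z_t-t\nabla u\in\mathcal B .
\]
The mean cost of $T^{(t)}$ is $\|Z_t\|^2/2$. It remains to show that $\nabla u\notin\mathcal B$.

Suppose that $\|\nabla u-\nabla f_j\|\to0$ with $f_j$ bounded and equivariant. The Poincar\'e inequality on a large smooth bounded domain gives $\sigma_{f_j}\to\sigma_u$ in $L^2(\Omega)$, uniformly on compact subsets of $G$. Each $\sigma_{f_j}$ is a coboundary. So $\sigma$ would be a limit of coboundaries, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts \textup{(ii)} and \textup{(iii)}]
A noncompact group with property (T) is nonamenable, and then $M$ is transient. Thus (ii) follows from Corollary~\ref{cor:T} and Proposition~\ref{prop:trans}.

In case (iii), $M$ is transient and $G$ does not have property (T). Take a cocycle as in (F2); its Hilbert space may be assumed separable. As in \cite{CW}, realize this space as a space of centered Gaussian variables on a probability space $\Omega'$ on which $G$ acts \cite[Appendix A.7]{BHV}. Let $\Omega$ be the product of $\Omega'$ and the canonical Poisson space. The cocycle is sub-Gaussian. It is not a limit of coboundaries in $L^2(\Omega)$, because the projection onto the Gaussian subspace commutes with $G$.

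Proposition~\ref{prop:tilt} gives invariant locally optimal couplings of finite but arbitrarily large mean cost. Among their ergodic components there are couplings with the same properties.
\end{proof}

\subsection{Factor allocations}
Here $\Omega$ is the canonical Poisson space. Let $f$ be a bounded centered function of the restriction of $\mu$ to a bounded set $B$. For compactly supported $a\in L^2(G)$ put
\[
J_fa=\int a(g)\,\pi(g)f\,dg .
\]

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item[(i)] $J_f$ extends to a bounded intertwining operator $L^2(G)\to L^2_0(\Omega)$. It maps cocycles to sub-Gaussian cocycles.
\item[(ii)] $L^2_0(\Omega)$ is a subrepresentation of a countable direct sum of copies of $L^2(G)$.
\item[(iii)] There are $f_j$ such that the operators $J_{f_j}^*J_{f_j}$ have norm at most $1$ and converge strongly to the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
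(i) Let $S$ be a compact symmetric neighborhood of the identity. Take a maximal family of disjoint sets $g_iS$, and partition $G$ into Borel sets $G_i\subset g_iS^2$. The variable $J_f(a1_{G_i})$ is centered and bounded by $C\|a1_{G_i}\|_2$. It depends only on $\mu$ in $G_iB$, and each of these sets meets boundedly many others. So the variables split into a bounded number of independent families. Hoeffding's inequality gives
\[
\P(|J_fa|>t\|a\|_2)\le Ce^{-t^2/C}.
\]
The intertwining property is immediate from the definition.

(ii) The adjoint maps $F$ to the continuous function $g\mapsto\E[F\,\pi(g)f]$. Take a sequence of functions $f$ which is dense in $L^2_0(\Omega)$. A weighted direct sum of the corresponding adjoints is bounded, injective and intertwining. Its polar decomposition gives the embedding.

(iii) We have $J_f^*J_fa(g)=\int a(gh)\,\gamma_f(h)\,dh$, where $\gamma_f(h)=\E[f\,\pi(h)f]$. After rescaling, it suffices to find $f\ne0$ with $\gamma_f\ge0$ supported in a given neighborhood of the identity.

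Choose $\dim M+2$ points $x_i$ in general position in a small ball, with distinct mutual distances. An isometry which permutes them fixes each of them, and so is the identity. Let $B_i=B(x_i,\eps)$ and
\[
f=\prod_i\bigl(1_{\{\mu(B_i)>0\}}-\P(\mu(B_i)>0)\bigr).
\]
By independence, $\gamma_f(h)=0$ unless each $B_i$ meets some $hB_j$. For small $\eps$, properness of the action then forces $h$ to be close to the identity. In that case the sets $B_i\cup hB_i$ are disjoint, and $\gamma_f(h)$ is the product of the covariances of $1_{\{\mu(B_i)>0\}}$ and $1_{\{\mu(hB_i)>0\}}$. These covariances are nonnegative.
\end{proof}

The transfer of cocycles from the regular representation in the following proof parallels the one for Bernoulli shifts in \cite{PS}.

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Since $G$ is nonamenable, $M$ is transient, and Proposition~\ref{prop:trans} gives existence. By (F3) and Lemma~\ref{lem:J}(ii), the action has a spectral gap.

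Suppose that $\beta_1^{(2)}(G)=0$ and that $G$ has no nonzero continuous homomorphism to $\R$. By (F3) and (F4), each component of a cocycle in $\bigoplus L^2(G)$ is the coboundary of some $F_i$. By \eqref{eq:gap}, $\sum\|F_i\|^2<\infty$, so the whole cocycle is a coboundary. Projecting, we get the same conclusion in $L^2_0(\Omega)$. A cocycle with values in the constants is a homomorphism, and hence vanishes. Proposition~\ref{prop:triv} gives uniqueness.

Conversely, a nonzero homomorphism $G\to\R$ is a sub-Gaussian cocycle in $L^2(\Omega)$. It is not a limit of coboundaries, because coboundaries are centered. If instead $\beta_1^{(2)}(G)\ne0$, let $\tau$ be a cocycle in $L^2(G)$ which is not a limit of coboundaries. By Lemma~\ref{lem:J}(iii), $J_{f_j}^*J_{f_j}\tau\to\tau$. So one of the sub-Gaussian cocycles $J_{f_j}\tau$ is not a limit of coboundaries either. In both cases Proposition~\ref{prop:tilt} gives a continuum of factor allocations.
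\end{proof}

\subsection{Recurrent manifolds}
Let $M$ be recurrent. Then $G$ has polynomial growth of degree $D\in\{1,2\}$ \cite{Los,VSC}. Consequently $\vol B(x,r)\asymp r^D$ for $r\ge1$, the volume is doubling, and
\[
\int_B|f-f_B|\,dx\le Cr\int_B|\nabla f|\,dx
\]
for every ball $B$ of radius $r$, where $f_B$ is the average over $B$ \cite{CS}. Fix $o\in M$ and write
\[
B_r=B(o,r),\qquad \|f\|_{\alpha,r}=\Bigl(r^{-D}\int_{B_r}|f|^\alpha dx\Bigr)^{1/\alpha},\qquad Hf(x)=\sup_{y\ne x}\frac{|f(x)-f(y)|}{\dd(x,y)} .
\]
Doubling and the Poincar\'e inequality imply the Sobolev and Morrey inequalities \cite{HK}. Together with the maximal theorem, these provide exponents $1<\alpha<2$ and $\gamma\ge\alpha'=\alpha/(\alpha-1)$ such that, for locally Lipschitz $f$ and $r\ge1$,
\begin{equation}\label{eq:sob}
\|f-f_{B_r}\|_{\alpha',r}\le Cr\|\nabla f\|_{\alpha,r},\qquad \int(Hf)^\gamma\,dx\le C\int|\nabla f|^\gamma\,dx .
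\end{equation}
Sums over $r$ will run through $1,2,4,\dots$. Put
\[
\Sigma(R)=\sum_{r\le R}r^{2-D},\qquad W_R(x,y)=\sum_{r\le16R}r^{1-D}1_{\{\dd(x,y)\le r\}} .
\]
Then $\Sigma(R)\to\infty$, and summing geometric series gives
\begin{equation}\label{eq:W}
\int W_R(x,y)^2\,dy+\sup W_R^2\le C\,\Sigma(R).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Suppose that $T=T_v$ is equivariant and fair. Put $\varphi=\varphi_v$ and $\Delta(x)=\dd(x,Tx)=|\nabla\varphi(x)|$. As in \cite{HMO}, we show that on $B_R$ the function $\Delta$ has size $O(\sqrt{\Sigma(R)})$ in $L^2$, and is therefore of smaller order in $L^\alpha$. This will contradict a lower bound of the type found in \cite{AKT}. Constants $C$ do not depend on the parameters $\delta,K,R$ below.

(i) \emph{Excluding long edges.} For small $\delta>0$ and large $K\ge1$, let $\mathcal E$ be the event that
\[
\vol(\{\Delta>K\}\cap B_r)\le\delta\vol B_r\qquad\text{for all }r\ge1 .
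\]
The maximal ergodic inequality gives
\begin{equation}\label{eq:max}
\P(\mathcal E^c)\le C\av{\Delta>K}/\delta .
\end{equation}
(Apply the Hardy--Littlewood inequality for radii at most $N$ to $1_{\{\Delta>K\}\cap B_{2N}}$, take expectations, use cocompactness, and let $N\to\infty$.) We work on $\mathcal E$. With $\theta=\delta^{1/\alpha-1/2}$, H\"older's inequality gives
\begin{equation}\label{eq:interp}
\|\Delta\|_{\alpha,r}\le CK+C\theta\|\Delta\|_{2,r}.
\end{equation}

Consider an edge $(x,Tx)$ of length $L\ge10K$ with an endpoint in $B_r$. Let $y$ lie within distance $L/10$ of the midpoint of a shortest geodesic from $x$ to $Tx$. If $\Delta(y)\le K$, local optimality gives
\[
L^2\le\dd(x,Ty)^2+\dd(y,Tx)^2\le(0.7L)^2+(0.6L)^2,
\]
which is false. So $\Delta>K$ on a ball of radius $L/10$ inside $B_{r+L}$, and $L^D\le C\delta(r+L)^D$. For small $\delta$ we conclude:
\begin{equation}\label{eq:short}
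\text{if }r\ge20K,\text{ every edge with an endpoint in }B_r\text{ has length at most }r/2 .
\end{equation}

(ii) \emph{An energy inequality.} Let $R\ge\max(20K,2r_0)$. Add a constant to $v$ so that $\varphi$ has average $0$ on $B_{5R}$. Let $0\le\eta\le1$ be $1/R$-Lipschitz, equal to $1$ on $B_{2R}$ and to $0$ outside $B_{3R}$. Since $c(x,Tx)=\varphi(x)-v(Tx)$ and $T$ is fair, \eqref{eq:short} gives
\[
\frac12\int_{B_R}\Delta^2\,dx\le\int\bigl(\eta(Tx)-\eta(x)\bigr)\varphi(x)\,dx+\int\eta\varphi\,dx-\int\eta v\,d\mu .
\]
Whenever $\kappa(x,\xi)>0$ we have $v(\xi)\ge\varphi(x)-C$ and $|\eta(\xi)-\eta(x)|\le C/R$. So the right side is at most
\[
\frac1R\int_{B_{5R}}\Delta|\varphi|\,dx+\int\eta\varphi\,(1-\rho)\,dx+C\int_{B_{5R}}\Bigl(1+\frac{|\varphi|}R\Bigr)\rho\,dx .
\]
Define
\[
Y_R=\|\rho\|_{2,5R}+R^{-D/2}\sup_f\int f(1-\rho)\,dx,
\]
where $f$ ranges over the Lipschitz functions which vanish outside $B_{3R}$ and satisfy $\int|\nabla f|^2dx\le1$. By \eqref{eq:sob}, the energy $e(R)=\|\Delta\|_{2,R}^2$ satisfies
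\[
e(R)\le C\|\Delta\|_{\alpha,5R}^2+C\bigl(1+\sqrt{e(5R)}\bigr)Y_R .
\]
By \eqref{eq:interp} and Young's inequality, for small $\delta$,
\begin{equation}\label{eq:iter}
e(R)\le\tfrac1{50}\,e(5R)+C(K^2+Y_R^2).
\end{equation}

(iii) \emph{Iteration.} We claim that $\E Y_R^2\le C\Sigma(R)$. The first term of $Y_R$ has a bounded second moment. For $f$ as in the second term, $\kappa f$ vanishes outside $B_{4R}$. For $y\in B_{4R}$, compare the averages of $f$ over successive dyadic balls about $y$, up to a radius in $(8R,16R]$. On the last ball $f$ vanishes on a fixed fraction of the volume. The Poincar\'e inequality and \eqref{eq:W} give
\[
|\kappa f(y)|\le C\int W_R(x,y)|\nabla f(x)|\,dx\le C\sqrt{\Sigma(R)} .
\]
Now $\int f(\rho-1)\,dx=\int\kappa f\,d(\mu-\vol)$. Let $(f_i)$ be an orthonormal basis, for the Dirichlet integral, of the Lipschitz functions vanishing outside $B_{3R}$. The expected square of the supremum equals $\int\sum_i(\kappa f_i(y))^2\,dy\le CR^D\Sigma(R)$. This proves the claim.

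By \eqref{eq:short}, $e(r)\le Cr^2$ for large $r$, so $50^{-j}e(5^jR)\to0$. Iterate \eqref{eq:iter} and use $\Sigma(5^jR)\le C5^j\Sigma(R)$. This gives $\E[e(R);\mathcal E]\le C(K^2+\Sigma(R))$. By \eqref{eq:interp},
\begin{equation}\label{eq:small}
\E\bigl[\|\Delta\|_{\alpha,3R}^2;\mathcal E\bigr]^{1/2}\le CK+C\theta\sqrt{\Sigma(R)} .
\end{equation}

(iv) \emph{The lower bound.} For each dyadic $r\le R$, let $z$ run through a maximal $r$-separated subset of $B_R$. It has $\asymp(R/r)^D$ elements. Put
\[
\tau_{r,z}=\bigl(1-\dd(\cdot,z)/r\bigr)_+,\qquad X_{r,z}=\int\tau_{r,z}\,d(\mu-\vol),\qquad \zeta=\sum_{r,z}r^{2-D}X_{r,z}\,\tau_{r,z}.
\]
We have $\E X_{r,z}^2\asymp r^D$ and $\E X_{r,z}^4\le Cr^{2D}$. Hence $Q=\int\zeta\,d(\mu-\vol)=\sum r^{2-D}X_{r,z}^2$ satisfies
\[
\E Q\ge R^D\Sigma(R)/C,\qquad (\E Q^2)^{1/2}\le CR^D\Sigma(R).
\]
The function $\zeta$ vanishes outside $B_{2R}$, and $\nabla\zeta(x)=\int h_x\,d(\mu-\vol)$ with a deterministic kernel satisfying $|h_x(y)|\le CW_R(x,y)$. Rosenthal's inequality for Poisson integrals and \eqref{eq:W} give $\E|\nabla\zeta(x)|^\gamma\le C\Sigma(R)^{\gamma/2}$. By \eqref{eq:sob}, $\E\|H\zeta\|_{\gamma,3R}^2\le C\Sigma(R)$.

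On $\mathcal E$, fairness and \eqref{eq:short} yield
\[
Q=\int\bigl(\zeta(Tx)-\zeta(x)\bigr)\,dx\le\int_{B_{3R}}\Delta\,H\zeta\,dx\le CR^D\|\Delta\|_{\alpha,3R}\|H\zeta\|_{\gamma,3R}.
\]
Split $\E Q$ according to $\mathcal E$, and use \eqref{eq:small} and the Cauchy--Schwarz inequality. Dividing by $R^D\Sigma(R)$ and letting $R\to\infty$, we get
\[
1\le C\theta+C\,\P(\mathcal E^c)^{1/2}.
\]
By \eqref{eq:max}, this fails if we choose first $\delta$ small and then $K$ large.
\end{proof}

\section{Laguerre tessellations with infinitely many centers}\label{sec:det}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
(i) Let $y_n$ be the point at distance $1$ from $x_n$ on a shortest geodesic to $\xi_n$. Pass to a subsequence with $y_n\to y$. For $z\in B(y,1/2)$ and large $n$ we have $\dd(z,\xi_n)\le\dd(x_n,\xi_n)-1/2$. Hence $c(x_n,\xi_n)-c(z,\xi_n)\ge\dd(x_n,\xi_n)/2-1/8\to\infty$.

(ii) The function $c(\cdot,\xi)$ is locally Lipschitz. Wherever it is differentiable, $\xi=\exp_x(-\nabla_xc(x,\xi))$ and $|\nabla_xc(x,\xi)|=\dd(x,\xi)$; see \cite{McC}. So the gradient of $c(\cdot,\xi)-c(\cdot,\xi')$ is nonzero almost everywhere, and its level sets are null. The image of $\vol|_K$ under this function is a finite measure without atoms. Its distribution function is uniformly continuous.

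(iii) Suppose that $c(x_n,\xi_n)+v(\xi_n)$ is bounded above, with $(x_n)$ bounded and $\xi_n\to\infty$. By (i), $\varphi_v=-\infty$ on an open ball, so $v$ is not admissible. For admissible $v$, therefore, $\varphi_v$ is locally a minimum of finitely many of the functions $c(\cdot,\xi)+v(\xi)$. The remaining assertions follow from (ii) and its proof.

(iv) The set of pairs with $c(x,\xi)+v(\xi)=\varphi_v(x)$ is closed. It satisfies the inequalities defining local optimality, since the prices cancel along a cycle. This proves one implication.

For the other we use Rockafellar's construction \cite{Roc}. Let $q$ be locally optimal and put
\[
a(\xi,\xi')=\inf\{c(x,\xi')-c(x,\xi):(x,\xi)\in\supp q\}<\infty .
\]
The sum of $a$ along every cycle is nonnegative. Fix $\xi_0\in\Xi$, and let $v(\xi)$ be the infimum of the sums of $a$ along finite chains from $\xi$ to $\xi_0$. Then $-a(\xi_0,\xi)\le v(\xi)\le a(\xi,\xi_0)$ and $v(\xi)\le a(\xi,\xi')+v(\xi')$. Thus $c(x,\xi)+v(\xi)=\varphi_v(x)$ on $\supp q$. The first marginal of $q$ is $\vol$, so $v$ is admissible, and $q=(\mathrm{id},T_v)_*\vol$ by (iii). The construction is measurable in $q$.

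If $v'$ induces the same coupling, then $\nabla\varphi_{v'}=\nabla\varphi_v$ almost everywhere by (iii). Since $M$ is connected, $\varphi_{v'}-\varphi_v$ is constant. Evaluating it on the cells, which have positive volume, shows that $v'-v$ is constant.
\end{proof}

\end{document}
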